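\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathsf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}

\begin{document}

\title[Variational estimates for Dunford--Schwartz operators]
{Weak type $(1,1)$ variational estimates for Dunford--Schwartz operators
along nested rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weak type $(1,1)$ oscillation, jump and variational inequalities for
the ergodic averages of $d$ commuting Dunford--Schwartz operators along any
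increasing sequence of rectangles. The constants do not depend on the operators
or on the rectangles. For $d=1$ this is the $L_1$ endpoint of a theorem of
Le Merdy and Xu. For measure preserving actions of $\Z^d$ it answers a question
of Jones, Rosenblatt and Wierdl. At this endpoint neither transference nor the
usual Calder\'on--Zygmund decomposition applies. We use a filling scheme instead,
and control its errors by boundary estimates and almost orthogonality.
\end{abstract}

\maketitle

\section{Introduction}

Variational inequalities bound the number and the size of the fluctuations of a
sequence of averages, and so give a quantitative form of pointwise convergence.
They go back to L\'epingle \cite{Le} for martingales and to Bourgain \cite{Bo}
for ergodic averages. For one measure preserving transformation, Jones, Kaufman,
Rosenblatt and Wierdl \cite{JKRW} obtained strong type $(p,p)$ and weak type
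$(1,1)$ estimates by comparing the averages with the dyadic martingale. Averages
over cubes in $\Z^d$ were treated in \cite{JRW03}; see also \cite{JOR,JSW}. This
paper settles two endpoint problems left by this theory.

The first concerns operators which are not induced by transformations. Let
$(X,\mu)$ be a $\sigma$-finite measure space. A linear operator on the complex
space $L_1(X)$ is a \emph{Dunford--Schwartz operator} if it contracts both the
$L_1$ norm and the $L_\infty$ norm. Its ergodic averages satisfy a weak type
$(1,1)$ maximal inequality \cite{DS}, and for positive operators Bishop \cite{Bi}
bounded the upcrossings of a fixed interval. Le Merdy and Xu \cite{LX} proved the
variational inequality in $L_p$ for $1<p<\infty$; related results for $p>1$ are
in \cite{MSZ,HLRX,PR}. Their proof dilates the operator to an isometry. The
projection back to the original space is not bounded on $L_{1,\infty}$, so this
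gives nothing for $p=1$. To our knowledge that case has remained open, even for
Markov operators.

The second concerns rectangles. Jones, Rosenblatt and Wierdl studied square
functions along nested rectangles of $\Z^d$ in \cite{JRW01}, and asked whether
they are of weak type $(1,1)$ when nothing is assumed on the eccentricities
\cite[Problem 7.5]{JRW03}. Krause \cite[Section 5]{Kra} obtained partial results
and left open the short part of the square function. The obstacle is that one
side may stay almost constant while another passes through many scales. The
kernels then fail H\"ormander's condition.

Our starting point is the work of Hong and Xu \cite{HX} on a noncommutative
square function whose kernel has no regularity. They show that regularity can be
replaced by two facts. An average sees a much finer scale only through a thin
boundary layer. And once the error terms are sorted by the gap $s$ between the
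two scales, almost orthogonality gives an $L_2$ bound which decays like
$2^{-s/2}$. We shall see that this mechanism needs no geometry on $X$.

\vskip 2mm

We now fix the notation for the main result. We call a Dunford--Schwartz operator
\emph{invertible} if it has an inverse which is again Dunford--Schwartz. Let
$T_1,\dots,T_d$ be commuting Dunford--Schwartz operators, and put
$T^m=T_1^{m_1}\cdots T_d^{m_d}$. A rectangle $R=I^1\times\dots\times I^d$ is
\emph{admissible} if each $I^i$ is a finite interval of integers containing $0$,
and $I^i\subset\N=\{0,1,\dots\}$ unless $T_i$ is invertible. Set
$$A_Rf=\frac1{|R|}\sum_{m\in R}T^mf .$$
Let $a=(a_t)$ be a sequence of complex numbers. For a nondecreasing sequence of
indices $\bt=(t_j)$ and for $r\ge1$, its oscillation and its $r$-variation are
$$O_{\bt}(a)=\Big(\sum_j\max_{t_{j-1}\le s,t\le t_j}|a_s-a_t|^2\Big)^{\frac12},
\qquad
V_r(a)=\sup_{\bt}\Big(\sum_j|a_{t_j}-a_{t_{j-1}}|^r\Big)^{\frac1r}.$$
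For $\eta>0$, the jump count $N_\eta(a)$ is the supremum of the $K$ for which
there are $s_1<t_1\le s_2<\dots\le s_K<t_K$ with $|a_{t_j}-a_{s_j}|>\eta$ for all
$j$. As usual $\|u\|_{1,\infty}=\sup_{\lambda>0}\lambda\mu\{|u|>\lambda\}$.

\begin{thm}\label{main}
Let $T_1,\dots,T_d$ be commuting Dunford--Schwartz operators and let
$R_0\subset R_1\subset\cdots$ be admissible rectangles. For $f\in L_1(X)$ write
$Af=(A_{R_t}f)_{t\ge0}$. There is a constant $C_d$, depending only on $d$, such
that
\begin{itemize}
\item[(i)] for every $\bt$,
$$\|O_{\bt}(Af)\|_{1,\infty}\le C_d\|f\|_1;$$
\item[(ii)] for every $\eta>0$,
$$\|\eta N_\eta(Af)^{1/2}\|_{1,\infty}\le C_d\|f\|_1;$$
\item[(iii)] for every $2<r<\infty$,
$$\|V_r(Af)\|_{1,\infty}\le C_d\frac r{r-2}\|f\|_1.$$
\end{itemize}
\end{thm}

The case $d=1$ solves the first problem, with absolute constants and with no
positivity assumption. The second is solved by the following special case.

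\begin{cor}\label{cor1}
Let $\Z^d$ act on $(X,\mu)$ by measure preserving transformations, and let
$R_0\subset R_1\subset\cdots$ be any finite rectangles of $\Z^d$ with sides
parallel to the axes. Then
$$\Big\|\Big(\sum_{t\ge0}|A_{R_{t+1}}f-A_{R_t}f|^2\Big)^{\frac12}\Big\|_{1,\infty}
\le C_d\|f\|_1 .$$
\end{cor}

The method also reaches the $g$-function of Stein \cite{St}. Let $(H_s)_{s\ge0}$
be a strongly continuous semigroup on $L_1(X)$ consisting of Dunford--Schwartz
operators. Its ergodic averages and its subordinated Poisson semigroup are
$$M_s=\frac1s\int_0^sH_u\,du,\qquad P_s=\int_0^\infty\theta(u)H_{s^2u}\,du,
\qquad\theta(u)=\frac{e^{-1/(4u)}}{2\sqrt\pi\,u^{3/2}}.$$

\begin{cor}\label{cor2}
For any $0<s_0<s_1<\cdots$, the estimates {\rm(i)--(iii)} hold for
$(M_{s_t}f)_t$ and for $(P_{s_t}f)_t$ with an absolute constant $C$. Moreover
$$\Big\|\Big(\int_0^\infty|s\,\partial_sP_sf|^2\frac{ds}s\Big)^{\frac12}
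\Big\|_{1,\infty}\le C\|f\|_1 .$$
\end{cor}

\begin{remark}
(i) In particular the constant in Corollary \ref{cor2} is dimension free for the
classical Poisson semigroup on $\mathbb R^n$ and for the one subordinated to the
Ornstein--Uhlenbeck semigroup.

(ii) Rectangles cannot be replaced by convex sets in Theorem \ref{main}. Take
$T_1=\mathrm{id}$ and $T_2=-\mathrm{id}$. The average of $T^mf$ over the lattice
trapezoid $([0,a)\times\{0\})\cup([0,b)\times\{1\})$ is $\frac{a-b}{a+b}f$. This
oscillates forever if $a$ and $b$ are increased alternately and fast enough.

(iii) The decomposition of Section 3.1 is pointwise. We make no claim about
Dunford--Schwartz operators on von Neumann algebras.
\end{remark}

The proof has three steps. First we run a Markov chain whose law at time $t$ is
uniform on $R_t$. We let $f$ travel along it and deposit mass at each point of
$X$ until the height $\lambda$ is reached. This is a version of the filling scheme
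of Chacon and Ornstein \cite{CO,Ch,Kre}, and the chain is the one used in
reservoir sampling \cite{Vi}. A related device, partial balayage, was used by
Ouyang, Spector and Stockdale \cite{OSS} to obtain a dimension free weak type
bound for Riesz transforms. Outside the filled set, $A_{R_t}f$ is a sum of
averages of the deposits.

Second, the average applied to a deposit made at an earlier scale differs from
$A_{R_t}$ only on boundary layers. Following \cite{HX}, we sort these errors by
the gaps between the scales. This leaves sequences $A_{R_t}Y_t$ in which $Y_t$ is
exponentially small in $L_\infty$ and has bounded variation in $L_1$.

Third, we estimate such sequences in $L_2$. An energy inequality reduces the
problem to one operator at a time. There transference is available, and we compare
with the dyadic martingale by almost orthogonality as in \cite{JKRW,JRW03,HX}.

Section 2 contains the preliminaries. The first two steps, and the proofs of
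Theorem \ref{main} and its corollaries, are in Section 3. The third step is in
Section 4, and the lemma on one operator is proved in the Appendix.

\section{Preliminaries}

\subsection{Dunford--Schwartz operators}
Let $\W$ be the algebra of functions $p(z)=\sum_{n\in\Z}\hat p(n)z^n$ on the unit
circle with $\|p\|_\W=\sum|\hat p(n)|<\infty$. Let $\W^+$ be the subalgebra where
$\hat p(n)=0$ for $n<0$. We say that $p\in\W$ \emph{acts} on a Dunford--Schwartz
operator $U$ if $p\in\W^+$ or $U$ is invertible. Then $p(U)$ is defined, and its
norm is at most $\|p\|_\W$ on $L_1$, $L_2$ and $L_\infty$. We use the same
notation for polynomials in $T=(T_1,\dots,T_d)$.

\begin{lem}\label{ds}
\begin{itemize}
\item[(i)] Let $(p_\gamma)$ be a finite family of trigonometric polynomials acting
on $T$, and let $u_\gamma\in L_1\cap L_\infty$. Then
$$\Big\|\sum_\gamma p_\gamma(T)u_\gamma\Big\|_\infty
\le\Big(\sum_{m\in\Z^d}\max_\gamma|\hat p_\gamma(m)|\Big)
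\Big\|\sum_\gamma|u_\gamma|\Big\|_\infty .$$
\item[(ii)] Let $p,q$ act on $U$ and let $\phi$ be invertible in $\W^+$. If
$|p|^2+|q|^2\le|\phi|^2$ on the unit circle, then
$$\|p(U)u\|_2^2+\|q(U)u\|_2^2\le\|\phi(U)u\|_2^2,\qquad u\in L_2.$$
\end{itemize}
\end{lem}

\begin{proof}
(i) The function $\sum_\gamma|T^mu_\gamma|$ is the supremum of
$|T^m\sum_\gamma c_\gamma u_\gamma|$ over a countable dense set of unimodular
families $(c_\gamma)$. So it is at most $\|\sum_\gamma|u_\gamma|\|_\infty$.
Multiply by $\max_\gamma|\hat p_\gamma(m)|$ and sum over $m$.

(ii) Let $\tilde U$ be a unitary dilation of the contraction $U$ of $L_2$
\cite[Chapter I]{SF}. If $U$ is invertible it is unitary, and we take
$\tilde U=U$. With $v=\phi(U)u$, the left side is at most
$\|(p/\phi)(\tilde U)v\|^2+\|(q/\phi)(\tilde U)v\|^2$. By the spectral theorem
this is at most $\|v\|_2^2$.
\end{proof}

\subsection{A seminorm on sequences}
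As in \cite{PX,MSZ}, it is convenient to replace the jump count by a convex
quantity. For a finite sequence $a$ and $\eta>0$ put
$$\rho_\eta(a)=\eta\sup_{\bt}\sum_j\big(|a_{t_j}-a_{t_{j-1}}|-\eta\big)_+ .$$
Then
\begin{equation}\label{jumps}
\eta^2N_{2\eta}(a)\le\rho_\eta(a)\le\sum_{k\ge0}2^{k+1}\eta^2N_{2^k\eta}(a).
\end{equation}
Let $\mathcal R$ consist of all the functionals $\rho_\eta$ and $O_{\bt}^2$. Each
$\rho\in\mathcal R$ is convex, and is unchanged when $a$ is multiplied by a
unimodular number. Also $\rho(a)\le V_2(a)^2\le4\sum|a_t|^2$, because
$\eta(u-\eta)_+\le u^2/4$. For a finite sequence $x=(x_t)$ in $L_2(X)$ define
$$[x]=\sup_{\rho\in\mathcal R}\Big(\int_X\rho(x)\,d\mu\Big)^{\frac12}.$$

\begin{lem}\label{semi}
\begin{itemize}
\item[(i)] $[\,\cdot\,]$ is a seminorm which vanishes on constant sequences. We
have $[x]^2\le4\sum_t\|x_t\|_2^2$, and $[(x_{j(t)})_t]\le[x]$ for every monotone
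map $j$.
\item[(ii)] If $x=z+v$ and $\|x_t\|_\infty\le\alpha$ for all $t$, then
$$[x]^2\le2[z]^2+4\alpha\sum_t\|v_t-v_{t-1}\|_1 .$$
\item[(iii)] If the index set is partitioned into intervals $J$ with first elements
$t_J$, then
$$[x]^2\le17\sum_J\big([x|_J]^2+\|x_{t_J}\|_2^2\big).$$
\item[(iv)] If $(\E_k)$ is a finite monotone family of conditional expectations,
then $[(\E_ku)_k]\le C\|u\|_2$ with $C$ absolute.
\end{itemize}
\end{lem}

\begin{proof}
(i) Since $\rho_\eta(ca)=|c|^2\rho_{\eta/|c|}(a)$, the map $x\mapsto[x]^2$ is
convex and homogeneous of degree two. So its square root is a seminorm. The rest
follows from the definitions.

(ii) If $\eta\ge2\alpha$, then $\rho_\eta(x)=0$. Otherwise
$\rho_\eta(x)\le\rho_\eta(z)+2\alpha V_1(v)$. For $O_{\bt}^2$, apply on each block
$[t_{j-1},t_j]$ the inequality
$$|x_s-x_t|^2\le\big(|z_s-z_t|+\min\{2\alpha,|v_s-v_t|\}\big)^2
\le2|z_s-z_t|^2+4\alpha|v_s-v_t|.$$

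(iii) Put $m_J=\max_{t\in J}|x_t|$. The blocks $[t_{j-1},t_j]$ contained in $J$
contribute at most $\rho'(x|_J)$ to $\rho(x)$, where $\rho'\in\mathcal R$ depends
only on $\rho$ and $J$. Any other block contributes at most $4\sum m_J^2$, the sum
being over the $J$ which it meets. Each $J$ meets at most two such blocks. Hence
$[x]^2\le\sum_J[x|_J]^2+8\sum_J\|m_J\|_2^2$. Finally
$\|m_J\|_2^2\le2\|x_{t_J}\|_2^2+2[x|_J]^2$, by using the oscillation with the
single block $J$.

(iv) For $O_{\bt}^2$ use Doob's inequality on each block and the orthogonality of
martingale differences. For $\rho_\eta$ use \eqref{jumps} and L\'epingle's jump
inequality $\eta^2\int N_\eta((\E_ku)_k)\,d\mu\le C\|u\|_2^2$; see
\cite{Le,PX,Bo}.
\end{proof}

\subsection{General notation}\label{notation}
In Sections 3 and 4 the sequence $R_0\subset\dots\subset R_\tau$ is finite. By
Lemma \ref{semi}(i) we may remove repetitions and insert further rectangles. So we
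assume that $R_0=\{0\}$, and that $R_t$ arises from $R_{t-1}$ by adding one integer
to one side. Thus
$$R_t=\prod_{i=1}^dI^i_{n_i(t)},\qquad
\{0\}=I^i_1\subset I^i_2\subset\cdots,\qquad|I^i_n|=n,$$
and at each step exactly one of the $n_i(t)$ increases by one. Put
$$A^i_n(z)=\frac1n\sum_{j\in I^i_n}z^j,\qquad\text{so that}\qquad
A_{R_t}=\prod_{i=1}^dA^i_{n_i(t)}(T_i).$$
We omit the index $i$ when a single direction is considered. We write
$\lg n=\lfloor\log_2n\rfloor$, and $|\bs|$ for the sum of the entries of a
multi-index $\bs$. Constants implied by $\lesssim$ and $\simeq$ depend only on $d$.

\section{Weak type $(1,1)$ estimates}

All the results of the Introduction will follow from the next statement.

\begin{thm}\label{strong}
Let $f\in L_1(X)$ and $\lambda>0$. There are a set $\Omega$ with
$\mu(\Omega)\le\|f\|_1/\lambda$ and a sequence $F=(F_t)_{0\le t\le\tau}$ in
$L_1\cap L_\infty$ such that $A_{R_t}f=F_t$ on $X\setminus\Omega$ and
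$$\max_t\|F_t\|_\infty\le3^d\lambda,\qquad[F]^2\lesssim\lambda\|f\|_1 .$$
\end{thm}

\subsection{A substitute for the Calder\'on--Zygmund decomposition}
Define a Markov chain $\xi_t\in R_t$ with $\xi_0=0$ as follows. Suppose that at
step $t$ the side $I^i_n$ becomes $I^i_{n+1}$. With probability $1/(n+1)$ the
$i$-th coordinate moves to the new point of $I^i_{n+1}$. Otherwise nothing moves.
Denote the transition probabilities by $\pi_t(m,m')$. If $T_i$ is not invertible,
the $i$-th coordinate never decreases. So for $k\le t$ and $m\in R_k$ we may define
$$Q_{k,m}(t)=\mathbb E\big(T^{\xi_t-m}\,\big|\,\xi_k=m\big).$$
The coordinates are independent. While a side grows from $I_a$ to $I_n$, the
corresponding coordinate stays in place with probability $a/n$, and ends at each
point of $I_n\setminus I_a$ with probability $1/n$. Hence
\begin{equation}\label{Q}
Q_{k,m}(t)=\prod_{i=1}^dq^i_{n_i(k),m_i,n_i(t)}(T_i),\qquad
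q_{a,m,n}(z)=\frac an+\frac1n\sum_{j\in I_n\setminus I_a}z^{j-m}.
\end{equation}
In particular $Q_{0,0}(t)=A_{R_t}$.

\begin{lem}\label{fill}
There are functions $g_{k,m}$, for $0\le k\le\tau$ and $m\in R_k$, such that
$G=\sum_{k,m}|g_{k,m}|$ satisfies $G\le\lambda$ and $\|G\|_1\le\|f\|_1$, and
\begin{equation}\label{F}
A_{R_t}f=F_t:=\sum_{k\le t}\sum_{m\in R_k}Q_{k,m}(t)g_{k,m}
\qquad\text{outside }\ \Omega:=\{G=\lambda\}.
\end{equation}
\end{lem}

\begin{proof}
Start with $f_{0,0}=f$. Suppose that the functions $f_{k,m}$, $m\in R_k$, and the
$g_{l,m}$ with $l<k$ have been defined. Let $\vartheta_k$ be the largest function
with values in $[0,1]$ such that
$$\sum_{l<k}\sum_m|g_{l,m}|+\vartheta_k\sum_m|f_{k,m}|\le\lambda .$$
Put
$$g_{k,m}=\vartheta_kf_{k,m},\qquad h_{k,m}=(1-\vartheta_k)f_{k,m},\qquad
f_{k+1,m'}=\sum_m\pi_{k+1}(m,m')T^{m'-m}h_{k,m}.$$
Then $G\le\lambda$. Where $\vartheta_k<1$ we have $G=\lambda$, so every $h_{k,m}$
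vanishes outside $\Omega$. Since the $T^{m'-m}$ contract $L_1$,
$$\sum_m\|f_{k+1,m}\|_1\le\sum_m\|h_{k,m}\|_1
=\sum_m\|f_{k,m}\|_1-\sum_m\|g_{k,m}\|_1 .$$
Summing over $k$ gives $\|G\|_1\le\|f\|_1$.

Fix $t$ and put $u_k=\sum_mQ_{k,m}(t)f_{k,m}$. For $k<t$ the Markov property says
that
$$Q_{k,m}(t)=\sum_{m'}\pi_{k+1}(m,m')Q_{k+1,m'}(t)T^{m'-m}.$$
Therefore $u_k=\sum_mQ_{k,m}(t)g_{k,m}+u_{k+1}$. Also $u_0=A_{R_t}f$, and
$u_t=\sum_m(g_{t,m}+h_{t,m})$ because $Q_{t,m}(t)$ is the identity. We obtain
$A_{R_t}f=F_t+\sum_mh_{t,m}$.
\end{proof}

Clearly $\mu(\Omega)\le\|f\|_1/\lambda$. The coefficients of $q_{a,m,n}$ are
dominated by those of $1+\frac1n\sum_{|j|<n}z^j$, whatever $a$ and $m$ are. So
Lemma \ref{ds}(i) gives $\|F_t\|_\infty\le3^d\lambda$. It remains to estimate $[F]$.

\subsection{Reduction to controlled sequences}
We say that $Y=(Y_t)_{0\le t\le\tau}$ is \emph{$(\alpha,\beta)$-controlled} if
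$$\max_t\|Y_t\|_\infty\le\alpha,\qquad
\|Y_0\|_1+\sum_{t=1}^\tau\|Y_t-Y_{t-1}\|_1\le\beta .$$
The following estimate is proved in Section 4.

\begin{prop}\label{L2}
If $Y$ is $(\alpha,\beta)$-controlled, then $[(A_{R_t}Y_t)_t]^2\lesssim\alpha\beta$.
\end{prop}

To bring $F$ into this form, consider for $a\le n$ and $m\in I_a$ the error
$$e_{a,m,n}=q_{a,m,n}-A_n .$$
The first assertion of the next lemma is the boundary estimate.

\begin{lem}\label{layer}
For all $n\ge1$ and $s\in\N$,
\begin{equation}\label{layer1}
\sum_{j\in\Z}\ \max_{\substack{a\le n,\ m\in I_a\\ \lg n-\lg a=s}}
|\hat e_{a,m,n}(j)|\le14\cdot2^{-s}.
\end{equation}
Moreover $\|e_{a,m,n}\|_\W\le2$ and $\|e_{a,m,n+1}-e_{a,m,n}\|_\W\le4/(n+1)$.
\end{lem}

\begin{proof}
We have
$$e_{a,m,n}=\frac an-\frac1n\sum_{j\in I_a}z^{j-m}+(z^{-m}-1)A_n .$$
If $\lg n-\lg a=s$, then $|m|<a<L:=2^{\lg n-s+1}$. The first term is at most $L/n$.
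The other two have coefficients of modulus at most $1/n$. These are supported at
distance less than $L$ from $0$ for the second term, and from the two endpoints of
$I_n$ for the third. So the left side of \eqref{layer1} is at most
$7L/n\le14\cdot2^{-s}$.

Both $q_{a,m,n}$ and $A_n$ have nonnegative coefficients of sum one. When $n$
increases by one, each is multiplied by $n/(n+1)$ and receives one more monomial
with coefficient $1/(n+1)$. This gives the last two bounds.
\end{proof}

\subsection{Estimate for $F$}
Insert $q=A+e$ in each factor of \eqref{Q} and expand. Let $S$ be the set of
directions in which $e$ is chosen, and sort the terms by the gaps
$s_i=\lg n_i(t)-\lg n_i(k)$, $i\in S$. This gives the finite sum
\begin{equation}\label{expand}
F_t=\sum_{S\subset\{1,\dots,d\}}\ \sum_{\bs\in\N^S}\
\prod_{i\notin S}A^i_{n_i(t)}(T_i)\;Y^{S,\bs}_t,\qquad
Y^{S,\bs}_t=\sum_{k,m}c_{k,m,t}(T)g_{k,m},
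\end{equation}
where
$$c_{k,m,t}(z)=\1_{\{t\ge k\}}\prod_{i\in S}
\1_{\{\lg n_i(t)-\lg n_i(k)=s_i\}}\;e^i_{n_i(k),m_i,n_i(t)}(z_i).$$

\begin{lem}\label{controlled}
The sequence $Y^{S,\bs}$ is $(C_d2^{-|\bs|}\lambda,\,C_d\|f\|_1)$-controlled.
\end{lem}

\begin{proof}
Lemma \ref{ds}(i), \eqref{layer1} and $G\le\lambda$ give
$\|Y^{S,\bs}_t\|_\infty\le14^{|S|}2^{-|\bs|}\lambda$.

Now fix $k$ and $m$. The times at which all the indicators in $c_{k,m,t}$ equal one
form an interval. On it, each $n_i(t)$ with $i\in S$ stays in one block
$[2^j,2^{j+1})$. By Lemma \ref{layer}, the corresponding factor has norm at most $2$
and total variation at most $4$ in $\W$. Counting also the two ends of the
interval, we get
$$\|c_{k,m,0}(T)\|_{L_1\to L_1}
+\sum_{t\ge1}\|c_{k,m,t}(T)-c_{k,m,t-1}(T)\|_{L_1\to L_1}\le2^{d+1}(d+1).$$
Multiply by $\|g_{k,m}\|_1$, sum over $k$ and $m$, and use $\|G\|_1\le\|f\|_1$.
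\end{proof}

Apply Proposition \ref{L2} to each term of \eqref{expand}, with $T_i$ replaced by
the identity for $i\in S$. By the triangle inequality,
$$[F]\lesssim\sum_S\sum_{\bs\in\N^S}2^{-|\bs|/2}(\lambda\|f\|_1)^{1/2}
\lesssim(\lambda\|f\|_1)^{1/2}.$$
This proves Theorem \ref{strong}.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
By monotone convergence it is enough to treat finitely many rectangles. Take
$\Omega$ and $F$ from Theorem \ref{strong}. Let $\Gamma$ be either $O_{\bt}$ or
$\eta N_\eta^{1/2}$. By \eqref{jumps} we have $\|\Gamma(F)\|_2\le2[F]$. Hence
$$\mu\{\Gamma(Af)>\lambda\}\le\mu(\Omega)+4\lambda^{-2}[F]^2
\lesssim\|f\|_1/\lambda,$$
which proves (i) and (ii).

For (iii), put $\Lambda=2\cdot3^d\lambda$. All increments of $F$ have modulus at
most $\Lambda$. Sorting them by dyadic size, we find
$$\int V_r(F)^r\,d\mu
\le\sum_{j\ge0}(2^{-j}\Lambda)^r\int N_{2^{-j-1}\Lambda}(F)\,d\mu
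\le\frac{16\Lambda^{r-2}[F]^2}{1-2^{2-r}}.$$
So $\mu\{V_r(Af)>\Lambda\}\lesssim\frac r{r-2}\|f\|_1/\Lambda$, and $\Lambda>0$ is
arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The operators induced by the action are invertible. Pick $m\in R_0$. The rectangles
$R_t-m$ are admissible, and $A_{R_t}f=A_{R_t-m}T^mf$. Apply Theorem \ref{main}(i)
with $t_j=j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix $f$ and $\lambda$. For $h=2^{-l}$, apply Theorem \ref{strong} to the operator
$H_h$ and the intervals $\{0,\dots,n-1\}$ with $n\le h^{-2}$. Call the exceptional
set $\Omega_h$. Along a subsequence, $\1_{\Omega_h}$ converges weakly in $L_2$ to a
function $0\le\omega\le1$ with $\|\omega\|_1\le\|f\|_1/\lambda$. The set
$\Omega=\{\omega>1/2\}$ has measure at most $2\|f\|_1/\lambda$.

Fix $0<s_0<\dots<s_K$. The Riemann sums $x^h_t=A_{\lceil s_t/h\rceil}(H_h)f$
converge in $L_1$ to $x_t=M_{s_t}f$, hence almost everywhere along a further
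subsequence. Let $\rho\ge0$ be continuous on $\mathbb C^{K+1}$. Truncating $\rho$
and restricting to sets of finite measure, we see that
$$\int(1-\omega)\rho(x)\,d\mu\le\liminf_h\int_{X\setminus\Omega_h}\rho(x^h)\,d\mu .$$
Take $\rho\in\mathcal R$, and then $\rho(a)=\max_t(|a_t|-3\lambda)_+$. It follows
that on the measure space $X\setminus\Omega$,
\begin{equation}\label{cont}
\|M_sf\|_\infty\le3\lambda,\qquad[(M_{s_t}f)_t]^2\le C\lambda\|f\|_1,
\end{equation}
for all $s>0$ and all finite increasing sequences $(s_t)$.

Put $k(u)=-u^2\theta'(u)$ and $k_1(u)=-2uk'(u)$. Both functions are
$O(\min\{u,u^{-1/2}\})$, and $\int_0^\infty k_1(u)\,du/u=0$. Integration by parts
gives
$$P_s=\int_0^\infty k(u)M_{s^2u}\frac{du}u,\qquad
s\,\partial_sP_s=\int_0^\infty k_1(u)(M_{s^2u}-M_{s^2})\frac{du}u .$$
By the first formula and Minkowski's inequality, \eqref{cont} holds for $P_s$ with
larger absolute constants. The proof of Theorem \ref{main} now gives (i)--(iii) for
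both families. Next, with norms taken in $L_2(X\setminus\Omega)$,
\begin{align*}
\int_0^\infty\|M_{s^2u}f-M_{s^2}f\|^2\frac{ds}s
&=\frac12\int_0^{|\log u|}\sum_{j\in\Z}\|M_{e^vu^{j+1}}f-M_{e^vu^j}f\|^2\,dv\\
&\le C|\log u|\,\lambda\|f\|_1
\end{align*}
by \eqref{cont}. By the second formula and Minkowski's inequality, the $g$-function
has norm at most $C(\lambda\|f\|_1)^{1/2}$ in $L_2(X\setminus\Omega)$. Chebyshev's
inequality finishes the proof.
\end{proof}

\section{The $L_2$ estimate for controlled sequences}

We now prove Proposition \ref{L2}. The only pointwise information we need is the
following lemma on a single operator. Its proof is in the Appendix.

\begin{lem}\label{one}
Let $U$ be a Dunford--Schwartz operator. Let $\chi_1,\dots,\chi_K\in\W$ act on $U$
and satisfy
\begin{equation}\label{chi}
|\chi_j(z)|^2\le\min\big\{2^j|1-z|,\,(2^j|1-z|)^{-1}\big\},\qquad|z|=1 .
\end{equation}
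Then for all $u_1,\dots,u_K\in L_2(X)$,
$$\Big[\Big(\sum_{j\le k}\chi_j(U)u_j\Big)_{0\le k\le K}\Big]^2
\le C\sum_j\|u_j\|_2^2,$$
where $C$ is absolute.
\end{lem}

\subsection{An energy inequality}
Put $w(z)=(1-z)^{1/4}$. Then $1-w$ has nonnegative Taylor coefficients of sum one.
For $\nu\ge1$ define
$$\phi_\nu=(1+\nu^{1/4}w)^{-1},\qquad\psi_\nu=\phi_\nu(1-\phi_\nu).$$
Expanding $\phi_\nu$ as a geometric series in $1-w$ shows that $\|\phi_\nu\|_\W=1$.
Thus $\phi_\nu(U)$ contracts $L_1$ and $L_\infty$. Also $\phi_\nu$ is invertible in
$\W^+$.

\begin{lem}\label{symbols}
Fix a direction $i$ and write $U=T_i$, $A_n=A_n^i$. Let $\nu/2\le\nu'<\nu$ be side
lengths in this direction, and let $\delta=1-\nu'/\nu$. For $u\in L_2$ put
$$\Delta(u)=\|\phi_{\nu'}(U)u\|_2^2-\|\phi_\nu(U)u\|_2^2 .$$
Then $\Delta(u)\ge0$, and the following hold.
\begin{itemize}
\item[(i)] $\|A_\nu(U)u\|_2\lesssim\|\phi_\nu(U)u\|_2$, also for $\nu=1$, and
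$$\|(A_\nu-A_{\nu'})(U)u\|_2^2\lesssim\delta\|\phi_\nu(U)u\|_2^2 .$$
\item[(ii)] $\|(A_\nu-A_{\nu'})(U)u\|_2^2\lesssim\delta^{1/2}\Delta(u)$.
\item[(iii)] If $\nu=2^j=2\nu'$, then $\|\psi_\nu(U)u\|_2^2\lesssim\Delta(u)$.
Moreover $A_\nu-A_{\nu'}=\chi_j\psi_\nu$, where $\chi_j$ acts on $U$ and satisfies
\eqref{chi} up to an absolute constant.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{ds}(ii) it suffices to prove the corresponding inequalities between
functions on the unit circle. Let $y=\nu|1-z|$ and $x=y^{1/4}$. Since
$\operatorname{Re}w\ge|w|/2$, we have
$$|\phi_\nu|\simeq\frac1{1+x},\qquad|\psi_\nu|\simeq\frac x{(1+x)^2}.$$
Write $b=\nu^{1/4}$ and $b'=(\nu')^{1/4}$, so that $b-b'\ge b\delta/4$. Then
$$|1+bw|^2-|1+b'w|^2=(b-b')\big(2\operatorname{Re}w+(b+b')|w|^2\big)
\ge\frac\delta4x(1+x).$$
Consequently
\begin{equation}\label{drop}
|\phi_{\nu'}|^2-|\phi_\nu|^2\ge\frac\delta4\,\frac x{(1+x)^3}
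\simeq\delta\min\{y^{1/4},y^{-1/2}\}.
\end{equation}
Next, $|A_\nu|\le\min\{1,2/y\}$. The coefficients of $A_\nu-A_{\nu'}$ have sum zero
and $\ell_1$ norm $2\delta$, and they are supported in $(-\nu,\nu)$. Hence
\begin{equation}\label{diff}
|A_\nu-A_{\nu'}|\le\min\{2\delta y,\,2\delta,\,6/y\}.
\end{equation}
For $y\le1$ the square of the right side is at most $4\delta^2y^2$. For $y\ge1$ it
is at most a constant times $\delta^{3/2}y^{-1/2}$. Together with \eqref{drop},
this gives (i) and (ii).

The first part of (iii) follows from \eqref{drop} and
$x^2(1+x)^{-4}\le x(1+x)^{-3}$. For the second, take
$$\chi_j=\frac{A_\nu-A_{\nu'}}{1-z}\;b^{-1}w^3(1+bw)^2 .$$
The quotient is a trigonometric polynomial, and it lies in $\W^+$ if $A_\nu$ and
$A_{\nu'}$ do. By \eqref{diff} we have $|\chi_j|\lesssim\min\{y,1/y\}^{3/4}$.
\end{proof}

\begin{lem}\label{energy}
Let $Y$ be $(\alpha,\beta)$-controlled, and let $\Phi_0,\dots,\Phi_\tau$ be
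Dunford--Schwartz operators. Then the numbers
$\varepsilon_t=\|\Phi_{t-1}Y_t\|_2^2-\|\Phi_tY_t\|_2^2$ satisfy
$\sum_{t=1}^\tau\varepsilon_t\le2\alpha\beta$.
\end{lem}

\begin{proof}
Rearranging the sum, we have
$$\sum_{t=1}^\tau\varepsilon_t\le\|\Phi_0Y_0\|_2^2
+\sum_{t=1}^\tau\big(\|\Phi_{t-1}Y_t\|_2^2-\|\Phi_{t-1}Y_{t-1}\|_2^2\big).$$
The first term is at most $\alpha\|Y_0\|_1$. For the others use
$\|u\|_2^2-\|v\|_2^2\le\|u+v\|_\infty\|u-v\|_1$.
\end{proof}

\subsection{Proof of Proposition \ref{L2}}
We expand each side length in base two, as in the Rademacher--Menshov argument. For
$n\ge1$ and $\ell\in\N$, let $n^{(\ell)}$ be the largest multiple of
$2^{\lg n-\ell}$ which does not exceed $n$. Thus $n^{(0)}=2^{\lg n}$, and
$n^{(\ell)}=n$ for $\ell\ge\lg n$. We get the finite sum
$$A_n=\sum_{\ell\ge0}D_{\ell,n},\qquad D_{0,n}=A_{n^{(0)}},\qquad
D_{\ell,n}=A_{n^{(\ell)}}-A_{n^{(\ell-1)}}\quad(\ell\ge1).$$
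The polynomial $D_{\ell,n}$ depends only on $n^{(\ell)}$. If $\ell\ge1$ and
$D_{\ell,n}\ne0$, it has the form considered in Lemma \ref{symbols}, with
$\delta\le2^{-\ell}$. In all cases $\|D_{\ell,n}\|_\W\le2^{1-\ell}$, and by Lemma
\ref{symbols}(i),
\begin{equation}\label{dom}
\|D^i_{\ell,n}(T_i)u\|_2^2\lesssim2^{-\ell}\|\phi_{n^{(\ell)}}(T_i)u\|_2^2 .
\end{equation}

Fix $\boldsymbol\ell=(\ell_1,\dots,\ell_d)\in\N^d$ and put
$$\mathbf D_t=\prod_{i=1}^dD^i_{\ell_i,n_i(t)}(T_i),\qquad x_t=\mathbf D_tY_t .$$
By the triangle inequality it suffices to prove
\begin{equation}\label{goal}
[x]^2\lesssim2^{-|\boldsymbol\ell|/2}\alpha\beta .
\end{equation}
The norm of $\mathbf D_t$ on $L_1$ and on $L_\infty$ is at most
$\kappa=2^{d-|\boldsymbol\ell|}$. Let
$$\nu_i(t)=n_i(t)^{(\ell_i)},\qquad\Phi_t=\prod_{i=1}^d\phi_{\nu_i(t)}(T_i),$$
and define $\varepsilon_t$ as in Lemma \ref{energy}. At each time $t\ge1$ at most
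one of the $\nu_i$ changes, and it at most doubles. If none changes, then
$\mathbf D_t=\mathbf D_{t-1}$ and $\varepsilon_t=0$.

Suppose that $\nu_i$ changes at time $t$, from $\nu'$ to $\nu$. Put
$$v=\prod_{l\ne i}\phi_{\nu_l(t)}(T_l)Y_t .$$
Since the operators commute, $\varepsilon_t=\Delta(v)\ge0$ in the notation of Lemma
\ref{symbols}. There are two cases.

\smallskip
\emph{Case 1: $\ell_i\ge1$.} We then call $t$ a \emph{cut}. Here $n_i(t)=\nu$.
Either $D^i_{\ell_i,\nu}=0$, or $\nu'=\nu^{(\ell_i-1)}$ and
$D^i_{\ell_i,\nu}=A_\nu-A_{\nu'}$. Apply \eqref{dom} in each direction $l\ne i$,
commuting that factor to the left each time. Then apply Lemma \ref{symbols}(ii).
We obtain
\begin{equation}\label{cut}
\|x_t\|_2^2\lesssim2^{-(|\boldsymbol\ell|-\ell_i)}\|D^i_{\ell_i,\nu}(T_i)v\|_2^2
\lesssim2^{-|\boldsymbol\ell|/2}\varepsilon_t .
\end{equation}

\emph{Case 2: $\ell_i=0$.} Here $\nu=2^j=2\nu'$ for some $j\ge1$. By Lemma
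\ref{symbols}(iii),
\begin{equation}\label{long}
(\mathbf D_t-\mathbf D_{t-1})Y_t=\chi^i_j(T_i)u_t,\qquad
u_t=\psi_\nu(T_i)\prod_{l\ne i}D^l_{\ell_l,n_l(t)}(T_l)Y_t .
\end{equation}
The same argument as in Case 1 gives
\begin{equation}\label{ut}
\|u_t\|_2^2\lesssim2^{-|\boldsymbol\ell|}\|\psi_\nu(T_i)v\|_2^2
\lesssim2^{-|\boldsymbol\ell|}\varepsilon_t .
\end{equation}

\smallskip
Partition $\{0,\dots,\tau\}$ into intervals $J$, starting a new one at $0$ and at
each cut. For $t\in J$,
$$x_t=x_{t_J}+\sum_{t_J<s\le t}(\mathbf D_s-\mathbf D_{s-1})Y_s
+\sum_{t_J<s\le t}\mathbf D_{s-1}(Y_s-Y_{s-1}).$$
In the first sum only Case 2 occurs. Group its terms according to the direction
$i$. For fixed $i$, the exponent $j$ in \eqref{long} increases strictly with $s$.
So each group is a monotone reparametrization of partial sums to which Lemma
\ref{one} applies with $U=T_i$. Now use Lemma \ref{semi}(ii), taking the second sum
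as the part of bounded variation. Since $\|x_t\|_\infty\le\kappa\alpha$, we get
from \eqref{ut}
$$[x|_J]^2\lesssim\sum_{s\in J,\ s>t_J}
\big(2^{-|\boldsymbol\ell|}\varepsilon_s+\kappa^2\alpha\|Y_s-Y_{s-1}\|_1\big).$$
Finally $\|x_0\|_2^2\le\kappa^2\alpha\beta$. So Lemma \ref{semi}(iii) and
\eqref{cut} yield
$$[x]^2\lesssim2^{-|\boldsymbol\ell|/2}\sum_{t=1}^\tau\varepsilon_t
+\kappa^2\alpha\beta .$$
By Lemma \ref{energy} this proves \eqref{goal}, and with it Proposition \ref{L2}.
\qed

\section*{Appendix. Proof of Lemma \ref{one}}

\emph{Step 1: the shift.} Let $U=\sigma$ be the shift $\sigma v(m)=v(m+1)$ on
$\ell_2(\Z)$, and write $\chi_j$ for $\chi_j(\sigma)$. Let $\E_k$ be the conditional
expectation onto the dyadic intervals of length $2^k$. Put
$$x_k=\sum_{j\le k}\chi_ju_j,\qquad u=x_K .$$
By \eqref{chi}, the function $\sum_j|\chi_j(z)|^2$ is bounded by an absolute
constant. So $\|u\|_2^2\lesssim\sum_j\|u_j\|_2^2$. We compare $x_k$ with
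$u-\E_ku$:
$$x_k-(u-\E_ku)=\sum_{j\le k}\E_k\chi_ju_j-\sum_{j>k}(1-\E_k)\chi_ju_j .$$
We claim that, in operator norm on $\ell_2(\Z)$,
\begin{equation}\tag{A.1}\label{ao}
\|\E_k\chi_j\|\lesssim2^{-(k-j)/4}\quad(j\le k),\qquad
\|(1-\E_k)\chi_j\|\lesssim2^{-(j-k)/4}\quad(j>k).
\end{equation}
Let $L=2^{\lceil(j+k)/2\rceil}$ and $B=\frac1L\sum_{l=0}^{L-1}\sigma^l$. The symbol
of $B$ satisfies $|B(z)|\le\min\{1,2/(L|1-z|)\}$ and
$|1-B(z)|\le\min\{2,L|1-z|\}$.

Suppose that $j\le k$, so that $L\le2^k$. For $l<L$, the sum of $v-\sigma^lv$ over
a dyadic interval of length $2^k$ involves only $l$ values of $v$ at each end. By
the Cauchy--Schwarz inequality, $\|\E_k(1-\sigma^l)\|\le2(l2^{-k})^{1/2}$. Hence
$\|\E_k(1-B)\|\le2(L2^{-k})^{1/2}$. By \eqref{chi} we also have $\|\chi_j\|\le1$ and
$\|B\chi_j\|\lesssim(2^j/L)^{1/2}$. This proves the first bound in \eqref{ao}.

Suppose that $j>k$. The discrete Poincar\'e inequality
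$\|(1-\E_k)v\|_2\le2^k\|(1-\sigma)v\|_2$ gives $\|(1-\E_k)B\|\le2^{k+1}/L$. By
\eqref{chi}, $\|(1-B)\chi_j\|\lesssim(L2^{-j})^{1/2}$. This proves the second bound.

By \eqref{ao} and Young's inequality,
$$\sum_k\|x_k-(u-\E_ku)\|_2^2\lesssim\sum_j\|u_j\|_2^2 .$$
The lemma for the shift now follows from Lemma \ref{semi}(i) and (iv).

\medskip
\emph{Step 2: transference.} This step combines the usual Markov chain dilation with
Calder\'on's transference argument \cite{Ca}. We give the details because
$[\,\cdot\,]$ is not a Bochner norm. Put $U^{(n)}=U^n$ for $n\ge0$ and
$U^{(n)}=(U^*)^{-n}$ for $n<0$, the adjoint being taken in $L_2$. If $\chi$ acts on
$U$, then
$$\chi(U)=\sum_n\hat\chi(n)U^{(n)}.$$
We take this formula as the definition of $\chi(U)$ for any Dunford--Schwartz
operator $U$ and any $\chi\in\W$, and prove the lemma in that generality.

Let $\mathcal P$ be a finite family of disjoint sets of finite positive measure, and
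let $\E_{\mathcal P}$ be the averaging projection onto the span of their indicators.
As $\mathcal P$ is refined and enlarged, the Dunford--Schwartz operators
$\E_{\mathcal P}U\E_{\mathcal P}$ and their adjoints converge strongly in $L_2$ to
$U$ and $U^*$. By Lemma \ref{semi}(i), $[\,\cdot\,]$ is continuous on $L_2^{K+1}$.
So we may assume that $X$ is finite, with masses $\mu_a>0$. Then $U$ is a matrix with
$$\sum_b|U_{ab}|\le1,\qquad\sum_a\mu_a|U_{ab}|\le\mu_b .$$

Add a point $*$ of mass $\mu_*=\mu(X)$, and extend $U$ and the $u_j$ by zero. For
$a,b\ne*$ put
$$p_{ab}=|U_{ab}|,\qquad p_{a*}=1-\sum_b|U_{ab}|,\qquad
\mu_*p_{*b}=\mu_b-\sum_a\mu_a|U_{ab}|,$$
and let $p_{**}=1-\sum_{b\ne*}p_{*b}\ge0$. This is a stochastic matrix with invariant
measure $\mu$. After normalizing $\mu$, let $(\zeta_n)_{n\in\Z}$ be the associated
stationary chain. Given the chain, let $\omega_n$ be the phase of
$U_{\zeta_n\zeta_{n+1}}$ if neither state is $*$, and an independent random sign
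otherwise. Define $c_0=1$ and $c_{n+1}=c_n\omega_n$ for $n\in\Z$. The Markov
property, forwards and backwards in time, gives
$$U^{(n)}u_j(\zeta_m)
=\mathbb E\big(\bar c_mc_{m+n}u_j(\zeta_{m+n})\,\big|\,\zeta_m\big),
\qquad m,n\in\Z .$$
Consider the bounded random sequences
$$v_j(m)=c_mu_j(\zeta_m),\qquad y_k=\sum_{j\le k}\chi_j(\sigma)v_j .$$
Then $x_k=\sum_{j\le k}\chi_j(U)u_j$ satisfies
$x_k(\zeta_m)=\mathbb E(\bar c_my_k(m)\,|\,\zeta_m)$. Let $\rho\in\mathcal R$. By
Jensen's inequality and stationarity,
$$(2M+1)\int\rho(x)\,d\mu\le\mathbb E\sum_{|m|\le M}\rho\big((y_k(m))_k\big).$$
Define $y_k^M$ like $y_k$, but with $v_j\1_{[-M,M]}$ in place of $v_j$. Since the
$\chi_j$ belong to $\W$, we have $\sum_{|m|\le M}|y_k(m)-y_k^M(m)|^2=o(M)$ uniformly
on the probability space. By Step 1 and Lemma \ref{semi}(i), the right side above is
therefore at most
$$C\,\mathbb E\sum_j\sum_{|m|\le M}|v_j(m)|^2+o(M)
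=C(2M+1)\sum_j\|u_j\|_2^2+o(M).$$
Divide by $2M+1$, let $M\to\infty$, and take the supremum over $\rho$. \qed

\end{document}
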